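\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{q}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{conventions}[thm]{Conventions}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\sC}{\mathcal C}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\spc}{\mathrm{sp}}
\newcommand{\ol}{\overline}

\begin{document}

\title{$R$-equivalence and odd torsion in anisotropic groups of type $E_8$}
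\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an anisotropic group of type $E_8$ whose group of
$R$-equivalence classes has an element of order $3$. This group is neither
$\A^1$-connected nor retract rational, even after a finite extension of degree
prime to $3$. We also show that, in characteristic $0$, the Chow group of
zero-cycles on a smooth compactification of a group of type $E_8$ can have
$p$-torsion exactly when $p$ is $2$ or $3$, and that $3$-torsion occurs only
for anisotropic groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simply connected, absolutely almost simple group over a field $F$
of characteristic $0$. The group $G(F)/R$ of $R$-equivalence classes is the
basic obstruction to the rationality of $G$. Balwe and Sawant \cite{BS}
identified it with the group $\pi_0^{\A^1}(G)(F)$ of $\A^1$-connected
components. Sawant \cite{Sa} has since proved that it vanishes over all
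extensions of $F$ if and only if $G$ is retract rational.

Nontrivial classes are well known in the classical types, through the work of
Platonov \cite{Pl} on $SK_1$ and of Chernousov--Merkurjev \cite{CM} on spinor
groups. Much less is known in type $E_8$, whose torsion primes are $2$, $3$ and
$5$. In this paper we determine which of these primes give an obstruction.

We write $\ol G$ for the wonderful compactification of a group $G$ of type
$E_8$, and $A_0(\ol G)$ for the degree $0$ part of $\CH_0(\ol G)$. A field is
\emph{$p$-special} if the degrees of all its finite extensions are powers of
$p$.

\begin{mainthm}
All fields in this statement have characteristic $0$.
\begin{enumerate}
\item Let $k$ be algebraically closed. There exist an anisotropic group $G$ of
type $E_8$ over $K=k(t_1,\dots,t_5)$, a point $c\in G(K)$ of order $3$, and a
homomorphism
\[
G(K)/R\longrightarrow \Z/3
\]
taking $c$ to a generator. Moreover, $[c]-[1]$ is nonzero in $\CH_0(\ol G)/3$.
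\item For a prime $p$, the following are equivalent:
\begin{enumerate}
\item[(a)] $p=2$ or $p=3$;
\item[(b)] $A_0(\ol G)$ has an element of order $p$ for some group $G$ of type
$E_8$ over some field;
\item[(c)] $G(F)/R\neq 1$ for some group $G$ of type $E_8$ over some
$p$-special field $F$.
\end{enumerate}
\item For every group $G$ of type $E_8$ over a field $F$, the exponent of
$G(F)/R$ divides $30$. It divides $p$ if $F$ is $p$-special.
\end{enumerate}
\end{mainthm}

The $3$-torsion has no counterpart for isotropic groups. The solution of the
Kneser--Tits problem for the index $E_{8,2}^{78}$, due to Thakur \cite{Th} and
Alsaody--Chernousov--Pianzola \cite{ACP}, implies that $A_0(\ol G)$ is a
$2$-group whenever $G$ is isotropic (Corollary \ref{cor isotropic}).

Our examples are obtained by twisting the split group by a finite abelian
subgroup with finite centralizer. The closest precedent is the computation of
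$SK_1$ of a totally ramified division algebra as a quotient of a group of roots
of unity; see \cite{HW}. We replace the reduced norm by an invariant built from
fixed points, following the method of Reichstein--Youssin and Koll\'ar--Szab\'o
\cite{RY1}. The finite subgroups that we use are not new. See \cite{Gr,DE} for
the abelian subgroups of $E_8$, and \cite{ORS} for recent applications of such
subgroups to torsors.

We do not settle the question, recalled in \cite{BS}, of whether $G(F)/R$ is
always abelian. In type $E_8$, the Main Theorem gives a positive answer over
$p$-special fields for $p\ne3$. It also shows that commutativity over a general
field cannot be obtained by proving that the exponent is $2$.

The paper is organized as follows. Section \ref{section fixed} introduces an
equivalence relation on fixed points and a specialization map with values in
its classes. Section \ref{section groups} applies this map to twisted groups
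and collects what we need about tori. The Main Theorem is proved in Section
\ref{section proof}.

\section{Preliminaries on fixed points}
\label{section fixed}

Let $k$ be an algebraically closed field of characteristic $0$ and let $A$ be a
finite abelian group. We call a subgroup $B\subset A$ \emph{cocyclic} if $A/B$
is cyclic.

\begin{defn}
Let $X$ be a projective variety over $k$ with an action of $A$. Two points of
$X^A(k)$ are \emph{linked} if they lie on the same connected component of $X^B$
for some cocyclic $B$. We write $\Phi(X)$ for the quotient of $X^A(k)$ by the
equivalence relation that this generates.
\end{defn}

Clearly $\Phi$ is a functor for equivariant morphisms. A \emph{modification} of
a smooth projective $A$-variety will mean a composite of blow-ups along smooth
$A$-stable centres. We use the following result of \cite{RY2}.

\begin{thm}[Reichstein--Youssin]
\label{thm resolution}
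An equivariant rational map from a smooth projective $A$-variety to a
projective $A$-variety becomes a morphism after a modification of the source.
\end{thm}

\begin{lem}
\label{lem blowup}
Let $\pi:X'\to X$ be a modification. Then $X'^A\to X^A$ is surjective and
$\Phi(X')\to\Phi(X)$ is bijective.
\end{lem}

\begin{proof}
We may assume that $\pi$ is a single blow-up, with centre $Z$ and normal bundle
$\mathcal N$. The fibre over a fixed point is the projective space of a linear
representation of $A$, so it contains a fixed point. Two distinct fixed points
of this fibre are eigenlines, for characters $\chi$ and $\chi'$ say. The line
joining them is fixed pointwise by the cocyclic subgroup
$\ker(\chi^{-1}\chi')$, so they are linked.

It remains to show that linked points $x,y\in X^A$ have linked lifts. Let $W$
be the component of $X^B$ containing them. It is smooth and $A$-stable.

If $W\not\subset Z$, let $W'$ be its strict transform. This is the blow-up of
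$W$ along the smooth subscheme $W\cap Z=W\cap Z^B$. If $W\subset Z$, decompose
$\mathcal N|_W$ into eigenbundles for $B$, and let $W'$ be the projectivization
of a nonzero one. This eigenbundle is $A$-stable because $A$ is abelian.

In both cases $W'$ is a connected subvariety of $X'^B$. Its fibres over $x$ and
$y$ are projective spaces of linear representations of $A$. Fixed points in
these two fibres are the required lifts.
\end{proof}

\begin{notation}
\label{notation twist}
Let $U$ be a faithful representation of $A$ whose dimension $r$ is the minimal
number of generators of $A$. Let $V=\P(U\oplus k)$ and let $v\in V^A$ be the
origin of $U$. The action on $U$ is diagonalizable, so $K=k(V)^A$ is a rational
function field in $r$ variables.

For a quasi-projective $A$-variety $X$, let ${}^\tau X$ be the twist of $X_K$
by the Galois extension $k(V)/K$. Thus ${}^\tau X(K)$ is the set of equivariant
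rational maps $V\dashrightarrow X$. It contains $X^A(k)$ as the set of constant
maps.
\end{notation}

Let $X$ be projective, possibly singular, and let $x\in{}^\tau X(K)$. Choose a
modification $V'\to V$ on which $x$ is a morphism, and a fixed point $v'\in V'$
above $v$. Let $\spc(x)\in\Phi(X)$ be the class of $x(v')$.

\begin{lem}
\label{lem sp}
The class $\spc(x)$ does not depend on the choices. For every $K$-morphism
$f:\P^1_K\to{}^\tau X$, we have $\spc(f(0))=\spc(f(\infty))$.
\end{lem}

\begin{proof}
By Lemma \ref{lem blowup}, all fixed points of $V'$ above $v$ have the same
class in $\Phi(V')$. By Theorem \ref{thm resolution}, any two modifications of
$V$ are dominated by a third. This proves the first assertion.

The morphism $f$ gives an equivariant rational map
$V\times\P^1\dashrightarrow X$, where $A$ acts trivially on $\P^1$. Choose a
modification $Y\to V\times\P^1$ on which it becomes a morphism $\tilde f$.

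Let $i\in\{0,\infty\}$. The map $Y\to V\times\P^1$ is an isomorphism over the
generic point of the divisor $V\times\{i\}$. Hence the inclusion of this
divisor lifts to an equivariant rational map $s_i:V\dashrightarrow Y$, and
$\tilde f\circ s_i=f(i)$. Choose $V'$ on which both $s_i$ are morphisms. Then
$s_i(v')$ is a fixed point above $(v,i)$, and $\spc(f(i))$ is the class of its
image under $\tilde f$.

The points $(v,0)$ and $(v,\infty)$ are linked by $\{v\}\times\P^1$. By Lemma
\ref{lem blowup}, $s_0(v')$ and $s_\infty(v')$ have the same class in
$\Phi(Y)$. Applying $\tilde f$ gives the second assertion.
\end{proof}

We next extend $\spc$ to zero-cycles. For a set $\Sigma$, let $\F_p[\Sigma]$
denote the $\F_p$-vector space with basis $\Sigma$.

\begin{lem}
\label{lem cycles}
Suppose that $A$ is a $p$-group, and let $X$ be a projective $A$-variety. There
is a homomorphism
\[
\mu:\CH_0({}^\tau X)\longrightarrow\F_p[\Phi(X)]
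\]
such that $\mu([x])=\spc(x)$ for all $x\in{}^\tau X(K)$.
\end{lem}

\begin{proof}
A fixed point of $\Sym^dX$ is an $A$-invariant effective cycle $z=\sum n_x[x]$.
Let $m(z)\in\F_p[\Phi(X)]$ be the image of $\sum_{x\in X^A}n_x[x]$. We claim
that $m$ factors through $\Phi(\Sym^dX)$.

Let $B$ be cocyclic and let $W$ be a connected component of $X^B$. For a
$B$-invariant effective cycle $z$, let $\deg_Wz$ be the degree of the part of
$z$ supported on $W$. Consider a specialization of such a cycle along a
valuation ring with algebraically closed fraction field. A $B$-fixed point of
the cycle stays in its component of $X^B$. Every other $B$-orbit has
cardinality divisible by $p$, and either all or none of its points specialize
into $W$. Thus $\deg_Wz$ modulo $p$ is invariant under specialization. It is
therefore constant on each connected component of $(\Sym^dX)^B$.

Now suppose that $z$ is $A$-invariant and that $W$ meets $X^A$. Then $W$ is
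$A$-stable, and counting $A$-orbits gives
\[
\deg_Wz\equiv\sum_{x\in W^A}n_x\pmod p.
\]
Each class in $\Phi(X)$ is a disjoint union of such sets $W^A$. Hence $m$ takes
the same value at linked points of $\Sym^dX$, which proves the claim.

An effective zero-cycle $z$ of degree $d$ on ${}^\tau X$ is a $K$-point of
$\Sym^d({}^\tau X)={}^\tau(\Sym^dX)$. Put $\mu(z)=m(\spc(z))$. Computing on a
common modification of $V$ shows that $\mu$ is additive, so it extends to all
zero-cycles.

Rational equivalence is generated by the images of the cycles
$\varphi^*[0]-\varphi^*[\infty]$, where $\varphi$ is a finite morphism to
$\P^1_K$ from a normal projective curve mapping to ${}^\tau X$. The fibres of
$\varphi$ define a morphism $\P^1_K\to\Sym^{\deg\varphi}({}^\tau X)$. So $\mu$
vanishes on these cycles by Lemma \ref{lem sp}.
\end{proof}

\section{Twisted groups and $R$-equivalence}
\label{section groups}

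\begin{defn}
Let $G$ be a connected reductive group over a field $F$ of characteristic $0$.
A point $g\in G(F)$ is \emph{$R$-trivial} if some rational map
$\P^1_F\dashrightarrow G$ takes the values $1$ and $g$ at two rational points.
These points form a normal subgroup $RG(F)$, and $G(F)/R=G(F)/RG(F)$.
\end{defn}

Since $G$ is unirational, $RG(F)$ is Zariski dense. Hence every class in
$G(F)/R$ contains a regular semisimple element, and so comes from $T(F)/R$ for
some maximal $F$-torus $T$.

Let $G_0$ be a connected adjoint semisimple group over $k$. Let
$A\subset G_0(k)$ be a finite abelian subgroup that is equal to its own
centralizer, and let $A$ act on $G_0$ by conjugation. For $B$ cocyclic, put
\[
T_B=Z_{G_0}(B)^0.
\]
This group is reductive, and a generator of $A/B$ acts on it with finitely many
fixed points. A connected linear group with such an automorphism is solvable
\cite[\S10]{St}. Thus $T_B$ is a torus.

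\begin{thm}
\label{thm criterion}
Let $G={}^\tau G_0$, and let $A_0\subset A$ be a subgroup containing
$A\cap T_B$ for every cocyclic $B$.
\begin{enumerate}
\item The group $G$ is anisotropic over $K$.
\item The projection $A\to A/A_0$ extends to a homomorphism
$\psi:G(K)\to A/A_0$ that is trivial on $RG(K)$.
\item If $A$ is a $p$-group, there is a homomorphism
$\CH_0(\ol G)\to\F_p[A/A_0]$ taking $[g]$ to the basis vector $\psi(g)$ for
every $g\in G(K)$.
\end{enumerate}
\end{thm}

\begin{proof}
If $A$ were contained in a proper parabolic subgroup $P$, it would lie in a
Levi subgroup of $P$, and so would centralize a nontrivial torus. Hence
$\Phi(G_0/P)$ is empty. The existence of $\spc$ shows that ${}^\tau(G_0/P)$ has
no $K$-point. This proves (1).

The wonderful compactification $\ol{G_0}$ is smooth and projective. Each of its
boundary orbits maps equivariantly to a variety $G_0/P\times G_0/P^-$ with $P$
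proper \cite{DP}. So the boundary contains no fixed point of $A$, and
$(\ol{G_0})^A=A$.

For $B$ cocyclic, $(\ol{G_0})^B$ is smooth, so its connected components are
irreducible. The component through $a\in A$ therefore meets $G_0$ exactly in
$aT_B$. Thus $a,a'\in A$ are linked if and only if $a^{-1}a'$ lies in some
$T_B$. We obtain a map $\Phi(\ol{G_0})\to A/A_0$.

Let $\psi$ be the composite of $\spc$ with this map. It extends the projection,
and it is trivial on $RG(K)$ by Lemma \ref{lem sp}. Given $g,h\in G(K)$, choose
a modification $V'$ on which $g$, $h$ and $gh$ are morphisms to $\ol{G_0}$.
Their values at $v'$ lie in $A\subset G_0$, so $(gh)(v')=g(v')h(v')$. This
proves (2). Part (3) follows from Lemma \ref{lem cycles}, since
$\ol G={}^\tau\ol{G_0}$.
\end{proof}

For the upper bounds we use the following results of \cite{CTS}.

\begin{thm}[Colliot-Th\'el\`ene--Sansuc]
\label{thm tori}
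Let $T$ be an $F$-torus split by a finite Galois extension $E/F$. There is an
$F$-torus $S$ split by $E$ such that $T(L)/R\simeq H^1(L,S)$, naturally in the
field extension $L/F$. If $E/F$ is cyclic, these groups are trivial.
\end{thm}

\begin{lem}
\label{lem tori}
Let $T$ be a maximal torus in a group of type $E_8$ over $F$, and suppose that
its splitting field has degree a power of $p$.
\begin{enumerate}
\item If $p\le5$, the root system has a Galois-stable subsystem of type
$(A_{p-1})^{8/(p-1)}$, and $T(F)/R$ is killed by $p$.
\item If $p\ge7$, then $T(F)/R$ is trivial.
\end{enumerate}
\end{lem}

\begin{proof}
The Galois group acts on the cocharacter lattice $\Lambda$ through a
$p$-subgroup of the Weyl group, which has order
$2^{14}\cdot3^5\cdot5^2\cdot7$. For $p\ge7$ this subgroup is cyclic, and
Theorem \ref{thm tori} gives (2).

The root system $E_8$ has $2025$ subsystems of type $A_1^8$, $11200$ of type
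$A_2^4$ and $12096$ of type $A_4^2$. These numbers are prime to $2$, $3$ and
$5$ respectively, so there is a stable subsystem as in (1).

Let $\Lambda'\subset\Lambda$ be the lattice that it spans, and let $T'$ be the
corresponding torus. The lattice $\Lambda$ is contained in the dual of
$\Lambda'$, and the discriminant group of $\Lambda'$ is killed by $p$. Hence
$p\Lambda\subset\Lambda'$, and the $p$-th power map of $T$ factors through
$T'$.

The torus $T'$ is a product of Weil restrictions of tori with cocharacter
lattice $A_{p-1}$. Every $p$-subgroup of $\mathrm{Aut}(A_{p-1})$ is cyclic, so
$T'(F)/R$ is trivial by Theorem \ref{thm tori}. This proves (1).
\end{proof}

\section{Proof of the main theorem}
\label{section proof}

\begin{conventions}
In this section $G_0$ is the group of type $E_8$ over $k$. We use the following
standard facts; see for instance \cite{Gr}.
\begin{enumerate}
\item Centralizers of semisimple elements of $G_0$ are connected.
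\item There are four classes of elements of order $3$, with centralizers of
dimensions $80$, $86$, $92$ and $134$. In the first case the centralizer is
$\SL_9/\mu_3$, its centre is generated by the given element, and
\[
\mathrm{Lie}(G_0)=\mathfrak{sl}_9\oplus\Lambda^3k^9\oplus(\Lambda^3k^9)^*.
\]
\item There is an involution with centralizer $\Spin_{16}/\langle z\rangle$,
where $z$ is a central element lying above $-1\in\SO_{16}$.
\end{enumerate}
\end{conventions}

\begin{thm}
\label{thm three}
There is a self-centralizing subgroup $A\simeq(\Z/3)^5$ of $G_0$ with a
subgroup $A_0$ of index $3$ that contains $A\cap T_B$ for every cocyclic $B$.
\end{thm}

\begin{proof}
Let $\zeta$ be a primitive ninth root of unity and let $\omega=\zeta^3$. Let
$x\in\SL_3$ be a cyclic permutation matrix, and let
$y=\mathrm{diag}(1,\omega,\omega^2)$. The matrices
\[
x\otimes1,\quad y\otimes1,\quad 1\otimes x,\quad 1\otimes y
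\]
generate an extraspecial group $\Gamma\subset\SL_9$ of order $3^5$ and exponent
$3$, with centre $\mu_3$. Let $A_0\simeq(\Z/3)^4$ be its image in
$\SL_9/\mu_3\subset G_0$. Let $c$ be the image of the scalar $\zeta$, and put
$A=A_0\times\langle c\rangle$.

\smallskip
\noindent\emph{Step 1: $A$ is self-centralizing.}
The centralizer of $A$ lies in $Z_{G_0}(c)=\SL_9/\mu_3$. Representatives of
$\Gamma/\mu_3$ form a basis of the matrix algebra $M_9$. They are eigenvectors
for conjugation by $A_0$, with pairwise distinct characters. An element of
$\SL_9$ whose image centralizes $A_0$ is also an eigenvector, so it is a scalar
multiple of an element of $\Gamma$. The scalar lies in $\mu_9$, so the image
lies in $A$.

\smallskip
\noindent\emph{Step 2: every $a\in A\setminus A_0$ has centralizer isomorphic
to $\SL_9/\mu_3$.}
This is clear for $a=c^{\pm1}$. Otherwise $a$ is the image of
$\zeta^{\pm1}\gamma$, with $\gamma\in\Gamma$ noncentral. The eigenvalues of
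$\gamma$ are $1,\omega,\omega^2$, each with multiplicity $3$. So $\gamma$ has
trace $-1$ on $\mathfrak{sl}_9$. Since $\det(1+t\gamma)=(1+t^3)^3$, it has
trace $3$ on $\Lambda^3k^9$ and on its dual. The trace of $a$ on
$\mathrm{Lie}(G_0)$ is therefore
\[
-1+3\omega+3\omega^2=-4.
\]
The same holds for $a^2$, so the centralizer of $a$ has dimension
$(248-4-4)/3=80$, as required.

\smallskip
\noindent\emph{Step 3: no $a\in A\setminus A_0$ lies in a torus $T_B$.}
Suppose that $a\in T_B$. Since $T_B$ is commutative, both $T_B$ and $A$ lie in
$H=Z_{G_0}(a)$. By Step 2 we may identify $H$ with $\SL_9/\mu_3$, and then $a$
is the image of a scalar of order $9$.

Through this identification $A$ acts on $M_9$ by conjugation. Its centralizer
is finite, so $M_9^A=k$. Hence the finite preimage of $A$ in $\SL_9$ acts
irreducibly on $k^9$. The kernel of a nonzero $A$-eigenvector in $M_9$ is
stable under this preimage, so every such eigenvector is invertible. The
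quotient of two eigenvectors with the same character is a scalar, so all
eigenspaces have dimension at most $1$.

Since $|A/B|\le3$, it follows that $M_9^B$ is either $k$ or $k[u]$, where $u$
is an eigenvector with nontrivial character. In the first case $Z_H(B)^0$ is
trivial, which contradicts $a\in T_B\subset Z_H(B)^0$.

In the second case $u^3$ is a scalar and $u$ is conjugate to $\omega u$. So $u$
has three eigenspaces of dimension $3$. In a suitable basis, the identity
component of $k[u]^\times\cap\SL_9$ is
\[
S=\{\mathrm{diag}(\alpha I_3,\beta I_3,\delta I_3):\alpha\beta\delta=1\},
\]
and $Z_H(B)^0=S/\mu_3$. The only scalars in $S$ are those of $\mu_3$. Hence
$a\notin Z_H(B)^0$, again a contradiction.
\end{proof}

\begin{thm}
\label{thm two}
There is a self-centralizing abelian subgroup $A\subset G_0$ of order $2^8$
with a subgroup $A_0$ of index $2$ that contains $A\cap T_B$ for every cocyclic
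$B$.
\end{thm}

\begin{proof}
Identify subsets of $\{1,\dots,16\}$ with vectors in $\F_2^{16}$, and put
$P_j=\{2j-1,2j\}$. Let $\sC$ be the binary code generated by the sets
$P_i\cup P_j$, where $i\ne j$ are both at most $4$ or both at least $5$,
together with
\[
\{1,3,5,7\}\cup P_5\qquad\text{and}\qquad P_1\cup\{9,11,13,15\}.
\]
The generators have even weights and even intersections, and $\dim\sC=8$. So
$\sC=\sC^\perp$. Every word outside the span of the sets $P_i\cup P_j$ has
weight at least $6$. Thus $\sC$ has no word of weight $2$ and exactly $12$
words of weight $4$.

Let $\varepsilon_i:\sC\to\F_2$ be the $i$-th coordinate. Self-duality says that
\begin{equation}
\label{eq dual}
\sum_{i\in J}\varepsilon_i=0\iff J\in\sC.
\end{equation}
In particular, the $\varepsilon_i$ are pairwise distinct.

For a set $I$ of even cardinality, let $e_I\in\Spin_{16}$ be the product of the
corresponding orthonormal basis vectors. Its image $d_I\in\SO_{16}$ is the
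diagonal matrix with entries $-1$ on $I$ and $1$ elsewhere. We have
\[
e_Ie_J=(-1)^{|I\cap J|}e_Je_I,\qquad e_I^2=(-1)^{|I|/2}.
\]
Let $A$ be the image of $\{\pm e_I:I\in\sC\}$ in
$H=\Spin_{16}/\langle z\rangle\subset G_0$. It is abelian of order $2^8$. It
contains the image $b$ of $-1$, and $Z_{G_0}(b)=H$. Let $A_0$ be the
$2$-torsion subgroup of $A$. It consists of the elements with $4$ dividing
$|I|$, and it has index $2$.

\smallskip
\noindent\emph{Step 1: $A$ is self-centralizing.}
Let $g\in\Spin_{16}$ map to an element centralizing $A$, and let $\bar g$ be
its image in $\SO_{16}$. Then $\bar gd_I\bar g^{-1}=(-1)^{\chi(I)}d_I$ for a
linear form $\chi$ on $\sC$. So $\bar g$ permutes the coordinate lines, and
translation by $\chi$ preserves the set $\{\varepsilon_i\}$.

If $\chi\ne0$, the coordinates fall into eight pairs with
$\varepsilon_i+\varepsilon_j=\chi$. By \eqref{eq dual}, the union of any two of
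these pairs lies in $\sC$. This gives $28$ words of weight $4$, which is
impossible. Hence $\chi=0$, the matrix $\bar g$ is diagonal, and $g=\pm e_J$
for some $J$. Since $-1\notin\langle z\rangle$, the commutation rule gives
$J\in\sC^\perp=\sC$.

\smallskip
\noindent\emph{Step 2: no $a\in A\setminus A_0$ lies in a torus $T_B$.}
Suppose that $a\in T_B$ is the image of $\pm e_I$, with $|I|\equiv2\pmod4$.
Then $b=a^2$ lies in $T_B$, so $T_B\subset Z_H(B)^0$.

The group $A$ acts on $e_i\wedge e_j\in\mathfrak{so}_{16}$ through the
character $\varepsilon_i+\varepsilon_j$, which has order $2$. Since $A/B$ is
cyclic and $T_B\ne1$, exactly one character $\chi$ of order $2$ is trivial on
$B$. The pairs $\{i,j\}$ with $\varepsilon_i+\varepsilon_j=\chi$ are disjoint,
and $Z_H(B)^0$ is the image of the product of their groups $\Spin_2$.

It follows that $d_I$ or $-d_I$ is a product of rotations in the corresponding
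planes. So either $I$ or its complement is a union of $m$ of these pairs. Both
sets lie in $\sC$, so \eqref{eq dual} gives $m\chi=0$. Thus $m$ is even and $4$
divides $|I|$, a contradiction.
\end{proof}

\begin{thm}
\label{thm five}
Let $G$ be a group of type $E_8$ over a $5$-special field $F$ of characteristic
$0$. Then $G(F)/R$ is trivial.
\end{thm}

\begin{proof}
By Lemma \ref{lem tori}, every maximal torus lies in an $F$-subgroup $H$ of
type $A_4\times A_4$. It suffices to show that $H(F)/R$ is trivial.

Since $F$ has no quadratic extension, the simply connected cover of $H$ is
$\SL_1(D_1)\times\SL_1(D_2)$, for central simple algebras $D_i$ of degree $5$.
Label the standard representations $V_i$ so that $V_1\otimes\Lambda^2V_2$
occurs in the adjoint representation of $G$. It occurs with multiplicity one,
so it is defined over $F$, and
\[
[D_1]+2[D_2]=0\quad\text{in }\mathrm{Br}(F).
\]
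Hence $D_1$ and $D_2$ have the same splitting fields. The group of reduced
norms of a central simple algebra is generated by the norms from its finite
splitting fields. So $D_1$ and $D_2$ have the same reduced norms over every
extension of $F$.

The kernel of the cover is $\{(\xi,\xi^2):\xi\in\mu_5\}$. Thus $H$ is the
quotient of
\[
\tilde H=\{(x_1,x_2)\in\GL_1(D_1)\times\GL_1(D_2):\Nrd(x_2)=\Nrd(x_1)^2\}
\]
by the subgroup $\{(t,t^2)\}\simeq\G_m$. By Hilbert's Theorem 90,
$\tilde H(F)\to H(F)$ is surjective.

Let $(x_1,x_2)\in\tilde H(F)$ and put $x_1(s)=1-s+sx_1$. There is an element
$x_2(s)\in D_2\otimes F(s)$ with reduced norm $\Nrd(x_1(s))^2$, and we may take
it to be regular and invertible at $s=0$ and $s=1$. Indeed, if $D_2$ is split,
a diagonal matrix will do. If $D_2$ is a division algebra, the valuations at
$0$ and $1$ extend to $D_2\otimes F(s)$, and an element whose reduced norm is a
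unit is itself a unit.

The values of the curve $(x_1(s),x_2(s))$ at $0$ and $1$ differ from $(1,1)$
and $(x_1,x_2)$ by elements of $\SL_1(D_2)(F)$. By Wang's theorem for algebras
of prime degree \cite{Wa}, these elements are products of commutators in
$D_2^\times$. They are $R$-trivial because $\GL_1(D_2)$ is open in an affine
space. Hence $(x_1,x_2)$ is $R$-trivial.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
\emph{Part (1).} Apply Theorem \ref{thm criterion} to the subgroup of Theorem
\ref{thm three}, and take $c\in A\setminus A_0$. The image of $[c]-[1]$ in
$\F_3[A/A_0]$ is the difference of two distinct basis vectors.

\smallskip
\noindent\emph{Part (3).} It suffices to bound the exponent of $T(F)/R$ for
every maximal torus $T$. Over a $p$-special field this is Lemma \ref{lem tori}.
In general, let $E/F$ be the splitting field of $T$. By Theorem \ref{thm tori}
and restriction--corestriction, $T(F)/R$ is a torsion group, and its
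$p$-primary part injects into $T(E_p)/R$, where $E_p$ is the fixed field of a
Sylow $p$-subgroup of $\mathrm{Gal}(E/F)$. By Lemma \ref{lem tori}, $T(F)/R$ is
killed by $2\cdot3\cdot5$.

\smallskip
\noindent\emph{Part (2).} The group $A_0(\ol G)$ is torsion, because $G$
becomes split, and hence rational, over a finite extension. For $p=2$ and
$p=3$, Theorems \ref{thm criterion}, \ref{thm three} and \ref{thm two} give a
group $G$ with a nonzero homomorphism from $A_0(\ol G)$ to an $\F_p$-vector
space. So (a) implies (b).

Suppose that (c) fails for $p$. Let $G$ be of type $E_8$ over any field $F$,
and let $F'$ be the fixed field of a Sylow pro-$p$ subgroup of the absolute
Galois group. All finite extensions $L$ of $F'$ are $p$-special, so
$G(L)/R=1$. Hence every closed point $x$ of $G_{F'}$ is rationally equivalent
on $\ol G_{F'}$ to $\deg(x)\cdot[1]$. These points generate
$\CH_0(\ol G_{F'})$ by the moving lemma, so $A_0(\ol G_{F'})=0$. The field $F'$
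is a union of finite extensions of $F$ of degree prime to $p$, so $A_0(\ol G)$
has no $p$-torsion. Thus (b) implies (c).

Finally, (c) implies (a) by Theorem \ref{thm five} and Lemma
\ref{lem tori}(2).
\end{proof}

\begin{cor}
Let $G$ be the group in part (1) of the Main Theorem, and let $L/K$ be a finite
extension of degree prime to $3$. Then $\pi_0^{\A^1}(G)(L)$ has an element of
order $3$. In particular, $G_L$ is neither $\A^1$-connected nor retract
rational.
\end{cor}

\begin{proof}
If $c$ were $R$-trivial over $L$, then $[L:K]\cdot([c]-[1])$ would vanish in
$\CH_0(\ol G)$, which is impossible. So $c$ has order $3$ in $G(L)/R$. This
group is $\pi_0^{\A^1}(G)(L)$ by \cite{BS}, and it is trivial for retract
rational groups \cite[Theorem 1]{Sa}.
\end{proof}

\begin{cor}
\label{cor isotropic}
If $G$ is an isotropic group of type $E_8$ over a field of characteristic $0$,
then $A_0(\ol G)$ is a $2$-group.
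\end{cor}

\begin{proof}
By the Main Theorem, only $3$-torsion has to be excluded. Over a $3$-special
field $L$, an isotropic group of type $E_8$ is split or has index
$E_{8,2}^{78}$ \cite{DG}. Its Whitehead group is trivial, by \cite{ACP,Th} in
the second case. So $G(L)/R=1$ by \cite[Th\'eor\`eme 7.2]{Gi}. We conclude as
in the proof that (b) implies (c).
\end{proof}

\begin{rmk}
For the group in part (1) of the Main Theorem, the map $G(K)/R\to A_0(\ol G)$
given by $g\mapsto[g]-[1]$ is neither surjective nor a homomorphism. Indeed,
the image of $2[c]-[1]$ in $\F_3[\Z/3]$ is not a basis vector. So this
zero-cycle of degree $1$ is not rationally equivalent to any point of $G(K)$.
\end{rmk}

\begin{rmk}
Let $G$ be of type $E_8$ over a $p$-special field $F$ of characteristic $0$. By
the Main Theorem, $G(F)/R$ is trivial for $p\ge5$ and abelian for $p=2$. For
$p=3$ it has exponent dividing $3$, and we do not know whether it is abelian.
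\end{rmk}

Our argument at the prime $5$ passes to an extension of degree prime to $5$.
This is harmless for zero-cycles, but we have no transfer map on $G(F)/R$. The
following question is therefore left open.

\begin{q}
Can $G(F)/R$ have an element of order $5$ for a group $G$ of type $E_8$?
\end{q}

\end{document}
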